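\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[left=3cm,top=3.5cm,right=3cm,bottom=3.5cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\la}{\lambda}
\newcommand{\Hset}{\mathcal{H}}
\newcommand{\Stop}{\mathcal{S}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\coker}{coker}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{example}[theo]{Example}

\begin{document}

\title{Undecidability of the Equivalence of Polynomial Matrices in Every Characteristic with Application to Linear Cellular Automata and Metabelian Groups}
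\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves that no algorithm decides the unimodular equivalence of polynomial matrices, or the isomorphism of finitely presented modules over polynomial rings, over a finite field. In fact, a single family of integer matrices gives this result over every nonzero commutative ring of coefficients. Five variables suffice for equivalence, four for similarity, and three for simultaneous similarity of pairs. One of the two matrices can be fixed, the other differs from it in one entry, and the two are always locally similar. The proof uses the units of a quaternion order to force the unknowns of a linear system to depend on one variable only. As applications, we show that algebraic conjugacy is undecidable for linear cellular automata and for abelian group shifts, and that the isomorphism problem is undecidable for finitely generated metabelian groups whose commutator subgroup has a given prime exponent.
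\end{abstract}

\section{Introduction}

The classification of polynomial matrices under unimodular equivalence is one of the oldest subjects of matrix theory. For one variable over a field it is completely understood \cite{gant}: two matrices of the same size are equivalent if and only if they have the same Smith form, and this form is obtained by finitely many elementary operations. Moreover, the Smith form is assembled from the elementary divisors, so equivalence is a local property. When it is applied to pencils $\la I-A$, this theory also solves the similarity problem for constant matrices.

Polynomial matrices in several variables describe linear systems of partial differential, delay and difference equations with constant coefficients. The intrinsic properties of such a system are those of the module presented by its matrix \cite{oberst,cluzeau}. It is therefore a basic question whether one can decide if two such matrices are equivalent, or if two finitely presented modules over a polynomial ring are isomorphic. In multidimensional systems theory, most of the work has concentrated on equivalence to a Smith form. Frost and Storey proposed a criterion for this and later found a counterexample to it \cite{frost78,frost81}, and the criterion has since been proved for several classes of matrices. See \cite{lu24,chen26,lu26} for recent results.

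Algorithms for the isomorphism problem are known in other important cases. These include modules over finite dimensional algebras \cite{chistov} and over finite rings \cite{ciocanea}, and the similarity of integer matrices \cite{grunewald,eick,bley}. One can also recognize free modules over a polynomial ring over a computable field, and compute bases for them \cite{logar}. In contrast, as far as we know, the literature contains neither an algorithm nor a proof of undecidability for arbitrary modules over multivariate polynomial rings, even if the field of coefficients has two elements.

The same question appears in two other areas. In symbolic dynamics, modules over Laurent polynomial rings over finite fields describe linear cellular automata and abelian group shifts \cite{kitchens,schmidt}. Conjugacy is undecidable for general cellular automata \cite{jalonen,salo} and for multidimensional shifts of finite type \cite{jeandel}. However, many properties that are undecidable in general become decidable, in every dimension, in the presence of a group structure \cite{beaur}. In group theory, these modules govern the finitely generated metabelian groups. Many decision problems for such groups are solvable \cite{bcr}, and their isomorphism problem is singled out in \cite{bmo} as the major open problem about them.

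In this paper we answer the question in the negative. We construct a square matrix $T$ and a matrix $H$ with only one nonzero entry, both over $\Z[x_1,x_2,z,t]$, for which
\[
\{\, n\geq 1 \;:\; T+x_1^nH \text{ is similar to } T \text{ over } \K[x_1,x_2,z,t]\,\}
\]
is an undecidable set, and is the same set for every nonzero commutative ring $\K$. The set does not change if Laurent polynomials are allowed, or if similarity is replaced by the unimodular equivalence of the associated pencils, or by the isomorphism of their cokernels. The precise statement is Theorem \ref{th:main}. We stress that it covers finite fields, which is the case needed in symbolic dynamics. In addition, $T+x_1^nH$ is locally similar to $T$ for every $n$, so no local invariant distinguishes the two matrices.

The idea of the proof is as follows. Linear systems over a polynomial ring are decidable. However, they become undecidable if some unknowns are required to depend only on $x_1$ and others only on $x_2$. An intertwining equation $SA=BS$ cannot impose such a requirement, since its solutions can be multiplied by arbitrary polynomials. The invertibility of $S$ can impose it. We use a quaternion order without zero divisors whose definition involves $x_1$ and $z$ but not $x_2$. The units of this order cannot depend on $x_2$. On the other hand, there are so many of them that every polynomial in $x_1$ can be read from a unit at $z=1$.

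Several ingredients have classical antecedents. Obtaining nonisomorphic modules from units that do not lift is the principle of Milnor patching \cite{milnor}. It underlies the examples of Swan \cite{swan} and of Ojanguren and Sridharan \cite{ojanguren}, and the latter rely on the fact that polynomial rings over division rings have only constant units. The way in which our units produce Laurent polynomials is related to the Magnus embedding \cite{magnus}. Encoding computations as linear relations among monomials is a familiar technique for solvable groups \cite{kharlampovich}. Finally, the reductions from tuples of matrices to a single matrix are variants of the constructions of Brenner \cite{brenner} and of Gelfand and Ponomarev \cite{gelfand}. We give complete proofs of the versions that we need, so the only substantial external result behind Theorem \ref{th:main} is Conway's theorem on the iteration of fractions.

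The remaining sections are arranged in the following way. Section \ref{sec:prelim} fixes the terminology and recalls Conway's theorem. Section \ref{sec:systems} introduces linear systems with separated unknowns, and Section \ref{sec:orders} studies the quaternion orders and their units. Both tools are combined in Section \ref{sec:main}, which contains the main theorem. Section \ref{sec:appl} is devoted to the applications, and Section \ref{sec:concl} to the conclusions and to the cases left open.

\section{Preliminaries}\label{sec:prelim}

All rings have an identity. The symbol $\F$ denotes an arbitrary field and $\K$ an arbitrary nonzero commutative ring. A matrix whose entries are polynomials with integer coefficients is regarded as a matrix with coefficients in $\K$ by means of the homomorphism $\Z\to\K$. The inputs of our decision problems are always matrices of this kind, so $\K$ does not need to be computable. We write
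\[
R:=\Z[x_1,x_2,z] \qquad\text{and}\qquad R_\F:=\F[x_1^{\pm1},x_2^{\pm1},z^{\pm1}].
\]

A square matrix over a commutative ring $A$ is unimodular if its determinant is a unit of $A$. Two matrices $P,Q\in A^{m\times m}$ are unimodularly equivalent if $UPV=Q$ for some unimodular matrices $U$ and $V$. In that case, the modules $\coker P:=A^m/PA^m$ and $\coker Q$ are isomorphic.

\begin{deff}\label{def:similar}
Let $\mathcal{A}=(A_1,\ldots,A_\kappa)$ and $\mathcal{B}=(B_1,\ldots,B_\kappa)$ be tuples of $m\times m$ matrices over a commutative ring $A$.
\begin{itemize}
\item[(i)] An \emph{intertwiner} from $\mathcal{A}$ to $\mathcal{B}$ is a matrix $S\in A^{m\times m}$ such that $SA_i=B_iS$ for all $i$.
\item[(ii)] $\mathcal{A}$ and $\mathcal{B}$ are \emph{similar} over $A$ if there is a unimodular intertwiner.
\item[(iii)] $\mathcal{A}$ and $\mathcal{B}$ are \emph{locally similar} over $A$ if they are similar over the localization $A_{\mathfrak p}$ for every prime ideal $\mathfrak p$ of $A$.
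\end{itemize}
The same terms are used for single matrices, which is the case $\kappa=1$.
\end{deff}

Observe that two intertwiners whose determinants generate the unit ideal are enough to guarantee local similarity, because no prime ideal contains both determinants.

Next, we recall the source of undecidability that we will use.

\begin{deff}\label{def:program}
A \emph{program} is a nonempty finite list $f_1,\ldots,f_h$ of positive rational numbers, none of which is an integer. It acts on an integer $m$ by replacing it with $f_im$, where $i$ is the least index for which $f_im\in\Z$. If there is no such index, the program \emph{stops}. The \emph{halting set} of the program consists of the integers $n\geq1$ from which the iteration stops after finitely many steps.
\end{deff}

\begin{theo}[Conway \cite{conway72,conway87}]\label{th:conway}
There exists a program whose halting set is undecidable.
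\end{theo}

This is obtained by simulating a register machine with undecidable halting set \cite{minsky}, with the registers and the state stored as exponents of primes. The exclusion of integers in Definition \ref{def:program} is harmless, since a list that contains an integer never stops. From now on we fix a program as in Theorem \ref{th:conway}, and we denote its halting set by $\Hset$.

\section{Linear systems with separated unknowns}\label{sec:systems}

In this section we express the condition $n\in\Hset$ as the solvability of a linear system in which only the right-hand side depends on $n$.

\begin{deff}[Separated solution]\label{def:separated}
Let $C\in\Z[x_1,x_2]^{q\times N}$ and $b\in\Z[x_1,x_2]^q$, and assign to each $k\in\{1,\ldots,N\}$ a \emph{type} $\tau(k)\in\{0,1,2\}$.
\begin{itemize}
\item[(i)] A \emph{separated solution over $\Z$} of $C\xi=b$ is a solution $\xi\in\Z[x_1,x_2]^N$ such that $\xi_k\in\Z[x_{\tau(k)}]$ whenever $\tau(k)\neq0$.
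\item[(ii)] A \emph{separated Laurent solution over $\F$} is a solution $\xi\in\F[x_1^{\pm1},x_2^{\pm1}]^N$ such that $\xi_k\in\F[x_{\tau(k)}^{\pm1}]$ whenever $\tau(k)\neq0$.
\end{itemize}
\end{deff}

Let $d\geq2$ be a common denominator of $f_1,\ldots,f_h$. The fraction that the program applies to $m$, if there is one, depends only on $m$ modulo $d$. Let $\Stop\subseteq\{0,\ldots,d-1\}$ be the set of residues at which the program stops, and note that $1\in\Stop$. For every other residue $r$ there are integers $a_r\geq1$ and $c_r\geq0$ such that the program acts as
\begin{equation}\label{eq:step}
dk+r\longmapsto a_rk+c_r\qquad\text{for all } k\in\Z .
\end{equation}
We introduce unknowns $\varphi_r$ of type $2$, $\psi_r$ and $\psi'_r$ of type $1$, and $\eta_r$ and $\eta'_r$ of type $0$. Here $0\leq r<d$, and the primed unknowns are present only for $r\notin\Stop$. For $n\geq1$, consider the system
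\begin{align}
\psi_r-\varphi_r+(x_2-x_1^{d})\,\eta_r&=0, && 0\leq r<d,\label{eq:sys1}\\
\psi'_r-\varphi_r+(x_2-x_1^{a_r})\,\eta'_r&=0, && r\notin\Stop,\label{eq:sys2}\\
\sum_{r=0}^{d-1}x_1^r\,\psi_r-\sum_{r\notin\Stop}x_1^{c_r}\,\psi'_r&=x_1^n.\label{eq:sys3}
\end{align}
It has the form $C\xi=b_n$, where $b_n:=[\,0\;\cdots\;0\;\;x_1^n\,]^T$. The matrix $C$, its size $q\times N$ and the types $\tau(k)$ do not depend on $n$, and they remain fixed in the rest of the paper.

\begin{prop}\label{prop:system}
For every $n\geq1$ the following statements hold:
\begin{itemize}
\item[\rm(a)] If $n\in\Hset$, then $C\xi=b_n$ has a separated solution over $\Z$.
\item[\rm(b)] If $C\xi=b_n$ has a separated Laurent solution over some field $\F$, then $n\in\Hset$.
\item[\rm(c)] $C\xi=b_n$ has a solution in $\Z[x_1,x_2]^N$, not necessarily separated.
\end{itemize}
\end{prop}

\begin{proof}
Part (a). Let $n=m_0,m_1,\ldots,m_e$ be the integers visited by the program, and write $m_i=dk_i+r_i$ with $k_i\geq0$ and $0\leq r_i<d$. Then $r_e\in\Stop$, and $r_i\notin\Stop$ for $i<e$. Define
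\[
\varphi_r(x_2):=\sum_{i\,:\,r_i=r}x_2^{k_i},\qquad \psi_r:=\varphi_r(x_1^d),\qquad \psi'_r:=\varphi_r(x_1^{a_r}).
\]
Since $x_2-x_1^a$ divides $\varphi_r(x_2)-\varphi_r(x_1^a)$ in $\Z[x_1,x_2]$ for every $a\geq1$, equations \eqref{eq:sys1} and \eqref{eq:sys2} can be solved for $\eta_r$ and $\eta'_r$. By \eqref{eq:step}, the left-hand side of \eqref{eq:sys3} equals $\sum_{i=0}^{e}x_1^{m_i}-\sum_{i=0}^{e-1}x_1^{m_{i+1}}=x_1^n$.

Part (b). Substituting $x_2=x_1^d$ in \eqref{eq:sys1} and $x_2=x_1^{a_r}$ in \eqref{eq:sys2}, we get $\psi_r=\varphi_r(x_1^d)$ and $\psi'_r=\varphi_r(x_1^{a_r})$. Hence, by \eqref{eq:sys3}, $x_1^n$ is an $\F$-linear combination of elements of the forms
\begin{equation}\label{eq:relations}
x_1^{dk+r}-x_1^{a_rk+c_r}\quad(r\notin\Stop)\qquad\text{and}\qquad x_1^{dk+r}\quad(r\in\Stop),
\end{equation}
with $k\in\Z$. Let $\chi:\F[x_1^{\pm1}]\to\F$ be the linear map such that $\chi(x_1^m)=0$ if the iteration from $m\in\Z$ stops, and $\chi(x_1^m)=1$ otherwise. It vanishes on all the elements in \eqref{eq:relations}. Therefore $\chi(x_1^n)=0$, that is, $n\in\Hset$.

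Part (c). Since $1\in\Stop$, we can take $\psi_1=\varphi_1=x_1^{n-1}$ and set the other unknowns equal to zero.
\end{proof}

\begin{example}
The construction makes sense for any program. For the one consisting of the single fraction $3/2$, we have $d=2$, $\Stop=\{1\}$, $a_0=3$ and $c_0=0$. The iteration from $n=4$ visits $4,6,9$. It gives $\varphi_0=x_2^2+x_2^3$ and $\varphi_1=x_2^4$, and \eqref{eq:sys3} reads $(x_1^4+x_1^6)+x_1\,x_1^8-(x_1^6+x_1^9)=x_1^4$.
\end{example}

\section{Quaternion orders and their units}\label{sec:orders}

We now attach an algebra to each of the three types of unknowns. In order to treat them together, we set $x_0:=2$. Let $A$ be a commutative ring containing elements $x_\tau$ and $z$, and let
\[
O_\tau(A):=A[s]/(s^2-x_\tau s+1).
\]
This ring has an $A$-linear automorphism $\alpha\mapsto\ol\alpha$ defined by $\ol s=x_\tau-s=s^{-1}$. It satisfies $\ol{\ol\alpha}=\alpha$ and $\alpha\ol\alpha\in A$ for all $\alpha$.

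\begin{deff}[The algebras $\Lambda_\tau$]\label{def:order}
For $\tau\in\{0,1,2\}$, we denote by $\Lambda_\tau(A)$ the $A$-algebra of the matrices
\[
\alpha+\beta j:=\begin{bmatrix}\alpha&\beta\\ z(z-1)\,\ol\beta&\ol\alpha\end{bmatrix},\qquad \alpha,\beta\in O_\tau(A).
\]
\end{deff}

The multiplication is determined by the rules $j\alpha=\ol\alpha j$ and $j^2=z(z-1)$. The algebra is a free $A$-module with basis $1,s,j,sj$, and we denote the coordinates of an element $v$ by
\[
v=v^{(0)}+v^{(1)}s+v^{(2)}j+v^{(3)}sj .
\]
The determinant $\Nm(\alpha+\beta j):=\alpha\ol\alpha-z(z-1)\beta\ol\beta\in A$ is multiplicative. An element with $\Nm(\alpha+\beta j)=1$ is a unit, with inverse $\ol\alpha-\beta j$.

From now on, the symbol $\equiv$ stands for congruence modulo $z-1$. Since $j^2\equiv0$, we have
\begin{equation}\label{eq:product}
(1+\gamma j)(\alpha+\beta j)\equiv\alpha+(\beta+\gamma\ol\alpha)j .
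\end{equation}
In particular, $(1+\gamma j)(1+\beta j)\equiv1+(\beta+\gamma)j$.

The next two lemmas are the core of the paper. The first one shows that every admissible value of an unknown of type $\tau$ is represented by a unit of $\Lambda_\tau(R)$.

\begin{lem}[Existence of units]\label{lem:lift}
Let $\xi\in\Z[x_1,x_2]$ if $\tau=0$, and let $\xi\in\Z[x_\tau]$ if $\tau\in\{1,2\}$. Then there is a unit $u$ of $\Lambda_\tau(R)$ such that $u\equiv1+\xi\,(s-1)j$.
\end{lem}

\begin{proof}
If $\tau=0$, then $(s-1)(\ol s-1)=2-x_0=0$. So $u:=1+\xi(s-1)j$ satisfies $\Nm(u)=1$.

Let $\tau\in\{1,2\}$. For $k\in\Z$, put $\theta:=s^k$, so that $\ol\theta=\theta^{-1}$, and define
\[
w_k:=\bigl(z+(1-z)\theta^{-1}\bigr)+(\theta-1)j .
\]
We have
\begin{align*}
\bigl(z+(1-z)\theta^{-1}\bigr)\bigl(z+(1-z)\theta\bigr)&=1+z(z-1)(2-\theta-\theta^{-1})\\
&=1+z(z-1)(\theta-1)(\theta^{-1}-1).
\end{align*}
Thus $\Nm(w_k)=1$ and $w_k$ is a unit. Moreover, $w_k\equiv1+(s^k-1)j$ and $w_k^{-1}\equiv1-(s^k-1)j$. The Laurent polynomial $(y-1)\,\xi(y+y^{-1})\in\Z[y^{\pm1}]$ vanishes at $y=1$, so it is a finite sum $\sum_k e_k(y^k-1)$ with $e_k\in\Z$. Setting $y=s$ yields $\xi\,(s-1)=\sum_ke_k(s^k-1)$, because $s+s^{-1}=x_\tau$. By \eqref{eq:product}, the product $u:=\prod_kw_k^{e_k}$, taken in any order, has the required property.
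\end{proof}

The second lemma shows that the units for the types $1$ and $2$ are essentially independent of the forbidden variable.

\begin{lem}[Rigidity of units]\label{lem:rigid}
Let $\F$ be a field and $\{\tau,\tau'\}=\{1,2\}$. Every unit of $\Lambda_\tau(R_\F)$ has the form $x_{\tau'}^{e}\,u'$, where $e\in\Z$ and the four coordinates of $u'$ belong to $\F[x_\tau^{\pm1},z^{\pm1}]$.
\end{lem}

\begin{proof}
Set $A:=\F[x_\tau^{\pm1},z^{\pm1}]$. We prove first that $\Lambda_\tau(A)$ has no zero divisors. The ring $B:=\F[x_\tau^{\pm1}][s]/(s^2-x_\tau s+1)$ is the localization of $\F[s^{\pm1}]$ at the nonzero element $s+s^{-1}$, so it is an integral domain. We have $O_\tau(A)=B[z^{\pm1}]$, and the conjugation acts on the coefficients. Hence the order of vanishing at $z=1$ is additive on products and invariant under conjugation. Consequently, $\alpha\ol\alpha$ has even order if $\alpha\neq0$, while $z(z-1)\beta\ol\beta$ has odd order if $\beta\neq0$. This implies that $\Nm(v)\neq0$ for every nonzero $v\in\Lambda_\tau(A)$. Since $\Nm$ is multiplicative and $A$ is an integral domain, there are no zero divisors.

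Now, $\Lambda_\tau(R_\F)$ is the ring of Laurent polynomials in the central variable $x_{\tau'}$ with coefficients in $\Lambda_\tau(A)$. Define the width of a nonzero Laurent polynomial as the difference between its highest and lowest exponents. In the absence of zero divisors, the width of a product is the sum of the widths. Therefore, every unit has width zero, which is the assertion.
\end{proof}

\begin{example}
In $\Lambda_1(R_\F)$, the element $1+\xi(s-1)j$ is invertible modulo $z-1$ for every $\xi\in\Z[x_1,x_2]$. By Lemma \ref{lem:lift}, it is congruent to a unit if $\xi=x_1^n$. By Lemma \ref{lem:rigid}, it is not if $\xi=x_2$. Observe that neither lemma places any restriction on the characteristic.
\end{example}

\section{Similarity and equivalence of polynomial matrices}\label{sec:main}

We proceed in three steps. We first translate the system $C\xi=b$ into a similarity problem for tuples of matrices over $R$. Then we replace the tuples by single matrices, at the cost of one more variable. Finally, we pass to the associated pencils.

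\subsection{Tuples of matrices in three variables}

Consider the $R$-algebra
\[
\Omega:=R\times\Lambda_{\tau(1)}(R)\times\cdots\times\Lambda_{\tau(N)}(R),
\]
which has one factor for each unknown and one additional factor $R$. Its elements are written as $v=(v_0,v_1,\ldots,v_N)$. It is a free $R$-module, and we denote by $\rho_1,\ldots,\rho_{4N+1}$ the basis that corresponds to the coordinates $v_0$ and $v_k^{(i)}$. Let $\ell:=2N+q$ and $v^{(3)}:=[\,v_1^{(3)}\;\cdots\;v_N^{(3)}\,]^T$. For $b\in\Z[x_1,x_2]^q$, we define the $R$-linear map $\Phi_b:\Omega\to R^\ell$ by
\begin{equation}\label{eq:Phi}
\Phi_b(v):=\bigl(v_1^{(0)}-v_0,\;v_1^{(1)},\;\ldots,\;v_N^{(0)}-v_0,\;v_N^{(1)},\;\;Cv^{(3)}-v_0\,b\bigr).
\end{equation}

\begin{deff}[The tuple associated with $b$]\label{def:tuple}
We denote by $\mathcal{A}(b)=(A_0,A_1,\ldots,A_{4N+1},E_b)$ the tuple of the matrices of the following endomorphisms of the free module $\Omega\oplus\Omega\oplus R^\ell$:
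\begin{align*}
A_0(v',v,y)&:=(v',\,0,\,0),\\
A_i(v',v,y)&:=(v\rho_i,\,0,\,0),\qquad i=1,\ldots,4N+1,\\
E_b(v',v,y)&:=\bigl(0,\,0,\,\Phi_b(v)+(z-1)y\bigr).
\end{align*}
\end{deff}

The matrices $A_i$ force an intertwiner to act on $\Omega$ as a left multiplication. The matrix $E_b$, which is the only one that depends on $b$, imposes the linear system modulo $z-1$.

\begin{theo}\label{th:tuple}
Let $b\in\Z[x_1,x_2]^q$. Then the following statements hold:
\begin{itemize}
\item[\rm(a)] If $C\xi=b$ has a separated solution over $\Z$, then $\mathcal{A}(0)$ and $\mathcal{A}(b)$ are similar over $R$.
\item[\rm(b)] If $\mathcal{A}(0)$ and $\mathcal{A}(b)$ are similar over $R_\F$, then $C\xi=b$ has a separated Laurent solution over $\F$.
\item[\rm(c)] If $C\xi=b$ has any solution in $\Z[x_1,x_2]^N$, then there are two intertwiners over $R$ from $\mathcal{A}(0)$ to $\mathcal{A}(b)$ whose determinants generate the unit ideal.
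\end{itemize}
\end{theo}

\begin{proof}
We start with a construction that serves for both (a) and (c). For $u\in\Omega$, let $L_u$ be the left multiplication by $u$. Given $R$-linear maps $X:R^\ell\to R^\ell$ and $Y:\Omega\to R^\ell$, define
\begin{equation}\label{eq:S}
S(v',v,y):=(uv',\;uv,\;Yv+Xy).
\end{equation}
This map commutes with all the $A_i$, and $\det S=(\det L_u)^2\det X$. Moreover, $SE_0=E_bS$ holds if and only if
\begin{equation}\label{eq:XY}
X\Phi_0=\Phi_bL_u+(z-1)Y .
\end{equation}

Suppose that $C\xi=b$ with $\xi\in\Z[x_1,x_2]^N$, and let $u=(1,u_1,\ldots,u_N)$ be any element of $\Omega$ such that
\begin{equation}\label{eq:u}
u_k\equiv1+\xi_k(s-1)j,\qquad k=1,\ldots,N.
\end{equation}
If $v_k=\alpha+\beta j$, then $u_kv_k\equiv\alpha+(\beta+\xi_k(s-1)\ol\alpha)j$ by \eqref{eq:product}. In particular, $L_u$ is block unitriangular modulo $z-1$, and so $\det L_u\equiv1$. In addition,
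\[
(s-1)\ol\alpha=v_k^{(0)}(s-1)+v_k^{(1)}(1-x_{\tau(k)}+s).
\]
Thus, modulo $z-1$, multiplication by $u$ preserves $v_0$, $v_k^{(0)}$ and $v_k^{(1)}$, and it adds $\xi_k(v_k^{(0)}+v_k^{(1)})$ to $v_k^{(3)}$. It follows that the first $2N$ entries of $\Phi_b(uv)$ are congruent to those of $\Phi_0(v)$. Since $C\xi=b$, the vector of its last $q$ entries is congruent to
\[
Cv^{(3)}+C\,\Bigl[\,\xi_k\bigl((v_k^{(0)}-v_0)+v_k^{(1)}\bigr)\Bigr]_{k=1}^{N}.
\]
The second summand is a linear function of the first $2N$ entries of $\Phi_0(v)$. Therefore, $\Phi_bL_u\equiv X\Phi_0$ for a lower unitriangular matrix $X$. Then $Y:=(X\Phi_0-\Phi_bL_u)/(z-1)$ has its entries in $R$ and satisfies \eqref{eq:XY}. We have obtained an intertwiner $S$ with $\det S=(\det L_u)^2\equiv1$.

Part (a). If $\xi$ is separated, Lemma \ref{lem:lift} allows us to choose units $u_k$ satisfying \eqref{eq:u}. Then $L_u$ is invertible, and so is $S$.

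Part (c). The choice $u_k=1+\xi_k(s-1)j$ gives an intertwiner whose determinant is congruent to $1$ modulo $z-1$. A second one is given by \eqref{eq:S} with $u=(z-1)\cdot1$, $X=(z-1)I$ and $Y=\Phi_0-\Phi_b$, which satisfy \eqref{eq:XY}. Its determinant is a power of $z-1$. The two determinants generate the unit ideal.

Part (b). We extend scalars to $R_\F$ without changing the notation. Let $S$ be a unimodular intertwiner. Since it commutes with $A_0$, it has the form $S_1\oplus S_2$, where $S_1$ is an automorphism of the first summand $\Omega$ and $S_2$ is an automorphism of $\Omega\oplus R_\F^\ell$. Let $\pi(v,y):=v$. The equations $SA_i=A_iS$ for $i\geq1$ give, by linearity,
\[
S_1(v\rho)=\bigl(\pi S_2(v,y)\bigr)\rho\qquad\text{for all } v,\rho\in\Omega \text{ and } y\in R_\F^\ell .
\]
Taking $\rho=1$, we get $\pi S_2(v,y)=S_1(v)$, and hence $S_1(v\rho)=S_1(v)\rho$. So $S_1=L_u$ with $u:=S_1(1)$, and $u$ is a unit of $\Omega$ because $S_1$ is bijective. Moreover, $S(0,1,0)=(0,u,y)$ for some $y$.

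By \eqref{eq:Phi}, $\Phi_0(1)=0$, so $E_0(0,1,0)=0$. From $SE_0=E_bS$ we deduce that $\Phi_b(u)+(z-1)y=0$, and thus $\Phi_b(u)\equiv0$. The component $u_0$ is a unit of $R_\F$. After dividing $u$ by it, we may assume that $u_0=1$. Then
\[
u_k^{(0)}\equiv1\quad\text{for all } k\geq 1,\qquad\text{and}\qquad Cu^{(3)}\equiv b .
\]
Hence the vector $\xi:=u^{(3)}|_{z=1}\in\F[x_1^{\pm1},x_2^{\pm1}]^N$ satisfies $C\xi=b$. To see that it is separated, let $\tau=\tau(k)\neq0$ and write $u_k=x_{\tau'}^eu'$ as in Lemma \ref{lem:rigid}. The congruence $u_k^{(0)}\equiv1$ says that $x_{\tau'}^{-e}\in\F[x_\tau^{\pm1}]$, which forces $e=0$. Therefore, $\xi_k\in\F[x_\tau^{\pm1}]$.
\end{proof}

\subsection{From tuples to single matrices}

Given a tuple $\mathcal{A}=(A_1,\ldots,A_\kappa)$ of matrices of the same size, let $\Delta(\mathcal{A}):=\diag(A_1,\ldots,A_\kappa)$. Let $J$ be the $\kappa\times\kappa$ block matrix with identity blocks on the first block superdiagonal and zeros elsewhere.

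\begin{lem}\label{lem:pair}
Let $\mathcal{A}$ and $\mathcal{B}$ be tuples over a commutative ring $A$, as in Definition \ref{def:similar}.
\begin{itemize}
\item[\rm(a)] If $S$ is an intertwiner from $\mathcal{A}$ to $\mathcal{B}$, then $I_\kappa\otimes S$ is an intertwiner from $(J,\Delta(\mathcal{A}))$ to $(J,\Delta(\mathcal{B}))$.
\item[\rm(b)] If these two pairs are similar over $A$, then so are $\mathcal{A}$ and $\mathcal{B}$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is immediate. For part (b), a unimodular intertwiner $S$ of the pairs commutes with $J$. So it is block upper triangular and all its diagonal blocks are equal to one matrix $S_0$, which must be unimodular. The diagonal blocks of the equation $S\Delta(\mathcal{A})=\Delta(\mathcal{B})S$ are $S_0A_i=B_iS_0$.
\end{proof}

Next, let $t$ be a new variable. With a pair $\mathcal{M}=(M_1,M_2)$ of $m\times m$ matrices we associate the $5m\times5m$ matrix
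\begin{equation}\label{eq:T}
T(\mathcal{M}):=\begin{bmatrix}
tI&0&0&0&0\\
0&t^2I&0&0&0\\
(t+t^2)I&t^2I&t^3I&0&0\\
(t+t^2+t^3)M_1&(t^2+t^3)I&0&t^4I&0\\
(t+t^2+t^3+t^4)M_2&(t^2+t^3+t^4)I&0&0&t^5I
\end{bmatrix}.
\end{equation}

\begin{lem}\label{lem:single}
Let $\mathcal{M}$ and $\mathcal{M}'$ be pairs of $m\times m$ matrices over an integral domain $A$.
\begin{itemize}
\item[\rm(a)] If $S$ is an intertwiner from $\mathcal{M}$ to $\mathcal{M}'$, then $I_5\otimes S$ is an intertwiner from $T(\mathcal{M})$ to $T(\mathcal{M}')$.
\item[\rm(b)] If $T(\mathcal{M})$ and $T(\mathcal{M}')$ are similar over $A[t^{\pm1}]$, then $\mathcal{M}$ and $\mathcal{M}'$ are similar over $A$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is clear from \eqref{eq:T}. For part (b), put $M_0:=M'_0:=I$, $D:=\diag(tI,t^2I,\ldots,t^5I)$ and
\[
G:=\begin{bmatrix}
I&0&0&0&0\\
0&I&0&0&0\\
M_0&I&(t-1)I&0&0\\
M_1&I&0&(t-1)I&0\\
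M_2&I&0&0&(t-1)I
\end{bmatrix},
\]
and define $G'$ from $\mathcal{M}'$ in the same way. A direct multiplication shows that
\begin{equation}\label{eq:diag}
G\,T(\mathcal{M})=DG\qquad\text{and}\qquad G'\,T(\mathcal{M}')=DG'.
\end{equation}
Let $S$ be a unimodular intertwiner over $A[t^{\pm1}]$. Over the field of fractions, $Z:=G'SG^{-1}$ commutes with $D$, and so $Z=\diag(Z_1,\ldots,Z_5)$. Each $Z_i$ appears as a block in one of the first two block columns of $ZG=G'S$, which shows that its entries are in $A[t^{\pm1}]$. Since $\det Z=\det S$, all the $Z_i$ are unimodular.

We now evaluate at $t=1$. For $i=3,4,5$, the $i$th block row of $G'(1)$ equals $M'_{i-3}$ times its first block row plus its second block row. The same relation then holds in $G'(1)S(1)=Z(1)G(1)$, which means that
\[
Z_i(1)\,M_{i-3}=M'_{i-3}\,Z_1(1)\qquad\text{and}\qquad Z_i(1)=Z_2(1).
\]
The case $i=3$ gives $Z_1(1)=Z_2(1)$. The cases $i=4,5$ then show that this unimodular matrix is an intertwiner from $\mathcal{M}$ to $\mathcal{M}'$.
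\end{proof}

\subsection{The main theorem}

With the vectors $b_n$ of Section \ref{sec:systems}, and with $b_0:=0$, we define for $n\geq0$
\[
\mathcal{M}_n:=\bigl(J,\Delta(\mathcal{A}(b_n))\bigr),\qquad T_n:=T(\mathcal{M}_n),\qquad T:=T_0 .
\]
We denote by $\nu$ the size of these last matrices, which does not depend on $n$. By \eqref{eq:Phi}, for $n\geq1$ the matrix $E_{b_n}-E_0$ has only one nonzero entry, equal to $-x_1^n$. Hence
\[
T_n=T+x_1^nH\qquad\text{for } n\geq1,
\]
where $H$ is a fixed matrix whose only nonzero entry is $-(t+t^2+t^3+t^4)$. Note also that $\det T_n=t^{3\nu}$, so $T_n$ is invertible over the Laurent polynomials.

\begin{theo}[Main theorem]\label{th:main}
Let $\K$ be a nonzero commutative ring and let $n\geq1$. The following statements are equivalent:
\begin{itemize}
\item[\rm(a)] $n\in\Hset$.
\item[\rm(b)] The pairs $\mathcal{M}_0$ and $\mathcal{M}_n$ are similar over $\K[x_1,x_2,z]$.
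\item[\rm(c)] $T$ and $T_n$ are similar over $\K[x_1,x_2,z,t]$.
\item[\rm(d)] The pencils $\la I-T$ and $\la I-T_n$ are unimodularly equivalent over $\K[x_1,x_2,z,t,\la]$.
\item[\rm(e)] Their cokernels over $\K[x_1,x_2,z,t,\la]$ are isomorphic modules.
\item[\rm(f)] Their cokernels over $\K[x_1^{\pm1},x_2^{\pm1},z^{\pm1},t^{\pm1},\la^{\pm1}]$ are isomorphic modules.
\item[\rm(g)] $T$ and $T_n$ are similar over $\K[x_1^{\pm1},x_2^{\pm1},z^{\pm1},t^{\pm1}]$.
\end{itemize}
In particular, none of the properties {\rm(b)--(g)} is decidable. Moreover, $T$ and $T_n$ are locally similar over $\K[x_1,x_2,z,t]$ for every $n$.
\end{theo}

\begin{proof}
If $n\in\Hset$, then Proposition \ref{prop:system}(a), Theorem \ref{th:tuple}(a) and Lemma \ref{lem:pair}(a) show that $\mathcal{M}_0$ and $\mathcal{M}_n$ are similar over $R$. This gives (b). Statement (b) implies (c) because $I_5\otimes S$ intertwines the matrices \eqref{eq:T} whenever $S$ intertwines the pairs. The implications from (c) to (d) and from (d) to (e) are immediate, and (f) follows from (e) by localization.

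Assume (f), and let $A:=\K[x_1^{\pm1},x_2^{\pm1},z^{\pm1},t^{\pm1}]$. Since $T_n$ is invertible over $A$, the cokernel of $\la I-T_n$ over $A[\la^{\pm1}]$ is the module $A^\nu$ with $\la$ acting as $T_n$. The same is true for $T$. An isomorphism between these two modules is a unimodular matrix $S$ over $A$ with $ST=T_nS$, which proves (g).

Assume (g), and let $\F$ be the quotient of $\K$ by a maximal ideal. Then $T$ and $T_n$ are similar over $R_\F[t^{\pm1}]$. By Lemmas \ref{lem:single}(b) and \ref{lem:pair}(b), the tuples $\mathcal{A}(0)$ and $\mathcal{A}(b_n)$ are similar over $R_\F$. Theorem \ref{th:tuple}(b) and Proposition \ref{prop:system}(b) then yield $n\in\Hset$.

Finally, Proposition \ref{prop:system}(c) and Theorem \ref{th:tuple}(c) provide, for every $n$, two intertwiners from $\mathcal{A}(0)$ to $\mathcal{A}(b_n)$ whose determinants generate the unit ideal of $R$. Lemmas \ref{lem:pair}(a) and \ref{lem:single}(a) turn them into intertwiners from $T$ to $T_n$. Their determinants are powers of the previous ones, so they also generate the unit ideal, and they still do so with coefficients in $\K$.
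\end{proof}

Theorem \ref{th:main} also has a consequence for the degrees of the transforming matrices, which is meaningful over fields such as $\mathbb{R}$ or $\mathbb{C}$.

\begin{cor}\label{cor:degree}
Let $\F$ be a field. There is no computable function $\delta$ such that, whenever $T$ and $T_n$ are similar over $\F[x_1,x_2,z,t]$, they have a unimodular intertwiner of total degree at most $\delta(n)$.
\end{cor}

\begin{proof}
Suppose that $\delta$ exists. The existence of an intertwiner of degree at most $\delta(n)$ with nonzero constant determinant amounts to the solvability of a finite system of polynomial equations with integer coefficients, which can be computed from $n$. If $n\in\Hset$, this system has a solution in $\F$. If $n\notin\Hset$, it has no solution in any field, by Theorem \ref{th:main}. Solvability in an algebraically closed field of a given characteristic is decidable, so $\Hset$ would be decidable.
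\end{proof}

\section{Application of the main theorem to symbolic dynamics and groups}\label{sec:appl}

In this section $p$ is an arbitrary prime and $\K=\F_p$. We write $(y_1,\ldots,y_5):=(x_1,x_2,z,t,\la)$, and we denote by $Q\cong\Z^5$ the group of the monomials in these variables and their inverses. For $n\geq0$, let $V_n$ be the cokernel of $\la I-T_n$ over $\F_p[Q]=\F_p[y_1^{\pm1},\ldots,y_5^{\pm1}]$. By Theorem \ref{th:main}, for $n\geq 1$ we have $V_n\cong V_0$ if and only if $n\in\Hset$.

\subsection{Linear cellular automata and group shifts}

Let $y_1,\ldots,y_k$ act on the configurations in $(\F_p^\nu)^{\Z^k}$ as the coordinate shifts. A \emph{linear cellular automaton} of dimension $k$ is a continuous additive map of this space into itself that commutes with the shifts. These maps are exactly the $\nu\times\nu$ matrices over $\F_p[y_1^{\pm1},\ldots,y_k^{\pm1}]$, and the bijective, or reversible, ones are the unimodular matrices. Two automata are \emph{algebraically conjugate} if they are conjugate by means of a reversible linear cellular automaton.

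A \emph{group shift} in $(\F_p^\nu)^{\Z^k}$ is a closed subgroup that is invariant under the shifts. Two group shifts are algebraically conjugate if there is an isomorphism of topological groups between them that commutes with the shifts. By Pontryagin duality, this happens if and only if their dual modules are isomorphic \cite{kitchens,schmidt}.

\begin{cor}\label{cor:ca}
For every prime $p$ the following statements hold:
\begin{itemize}
\item[\rm(a)] There is a reversible linear cellular automaton of dimension $4$ over $\F_p$ such that no algorithm decides whether a given reversible linear cellular automaton is algebraically conjugate to it.
\item[\rm(b)] There is a group shift in $(\F_p^\nu)^{\Z^5}$ such that no algorithm decides whether a group shift, given by finitely many linear local rules, is algebraically conjugate to it.
\end{itemize}
\end{cor}

\begin{proof}
The matrices $T_n$ define reversible automata of dimension $4$, so part (a) is Theorem \ref{th:main}(g). For part (b), consider the group shifts $\{c : (\la I-T_n)^Tc=0\}$. Their dual modules are the $V_n$, and Theorem \ref{th:main}(f) applies.
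\end{proof}

\subsection{Metabelian groups}

Every finitely generated metabelian group has a finite presentation in the variety of metabelian groups, and such presentations are the usual inputs of the isomorphism problem \cite{bcr,bmo}. We would like to use the semidirect products $V_n\rtimes Q$, but an isomorphism between them might act nontrivially on $Q$. We prevent this by adding a fixed summand.

For $i=1,\ldots,5$, choose an irreducible polynomial $h_i\in\F_p[y]$ of degree $2i+1$, and define
\[
W:=\bigoplus_{i=1}^5\F_p[Q]/(h_i(y_i))\qquad\text{and}\qquad\Gamma_n:=(V_n\oplus W)\rtimes Q .
\]
These groups are finitely generated and metabelian, and their commutator subgroups have exponent $p$.

\begin{lem}\label{lem:groups}
$\Gamma_n\cong\Gamma_0$ if and only if $V_n\cong V_0$ as $\F_p[Q]$-modules.
\end{lem}

\begin{proof}
The sufficiency is clear. Conversely, let $\phi:\Gamma_0\to\Gamma_n$ be an isomorphism. The elements of finite order of $\Gamma_n$ form the subgroup $V_n\oplus W$. So $\phi$ maps $V_0\oplus W$ onto $V_n\oplus W$ and induces an automorphism $\sigma$ of $Q$, and $\phi(fv)=\sigma(f)\phi(v)$ for all $f\in\F_p[Q]$ and $v\in V_0\oplus W$.

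Let $g:=\prod_{i=1}^5(\la-t^i)$. By \eqref{eq:diag}, $T_n$ is diagonalizable over the field of fractions with eigenvalues $t,\ldots,t^5$. Hence the annihilator of $V_n$ is $(g)$. The ten elements $\la-t^i$ and $h_i(y_i)$ are pairwise nonassociate primes of $\F_p[Q]$, and their product generates the annihilator of $V_n\oplus W$ for every $n$. Therefore, $\sigma$ permutes them up to units.

The Newton polytope of each of these primes is a segment, whose lattice length is $1$ for $\la-t^i$ and $2i+1$ for $h_i(y_i)$. Lattice lengths are preserved by $\sigma$ and by multiplication by units. So $\sigma(h_i(y_i))$ is an associate of $h_i(y_i)$, and comparing the directions of the segments gives $\sigma(y_i)=y_i^{\pm1}$. If $\sigma(y_i)=y_i^{-1}$, then inversion permutes the $2i+1$ distinct roots of $h_i$ and must fix one of them. That root is $\pm1$, which contradicts the irreducibility of $h_i$. Thus $\sigma$ is the identity, and $\phi$ is an isomorphism of modules from $V_0\oplus W$ to $V_n\oplus W$. Since multiplication by $g$ is injective on $W$, its kernel on $V_n\oplus W$ is $V_n$. Consequently, $\phi(V_0)=V_n$.
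\end{proof}

\begin{cor}\label{cor:groups}
For every prime $p$, the isomorphism problem is undecidable for the finitely generated metabelian groups whose commutator subgroup has exponent $p$, even if one of the two groups is fixed.
\end{cor}

\begin{proof}
In view of Lemma \ref{lem:groups}, it is enough to compute from $n$ a metabelian presentation of $\Gamma_n$. Take as generators $y_1,\ldots,y_5$ and the module generators $e_1,\ldots,e_{\nu+5}$ of $V_n\oplus W$. Impose the relations
\[
[y_i,y_{i'}]=[e_k,e_l]=[e_k,[e_l,y_i]]=e_k^p=1,
\]
together with the $\nu+5$ module relations written as products of conjugates. In the metabelian group so defined, the commutator subgroup is generated by the $[e_l,y_i]$ as a module over the abelianization. Each $e_k$ acts on it as a module automorphism that fixes these generators, so $e_k$ centralizes it. Hence the normal closure of the $e_k$ is abelian, and the group is $\Gamma_n$.
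\end{proof}

\section{Conclusions and future work}\label{sec:concl}

We have shown that the equivalence of polynomial matrices and the isomorphism of modules over polynomial rings are undecidable in five variables, over every nonzero commutative ring and in particular over every finite field. The undecidability already occurs for a fixed pencil and for perturbations of one of its entries, all of which are locally equivalent to it. The argument rests on two properties of one quaternion order: its units are independent of any additional variable, and their residues at $z=1$ represent all the polynomials in the variable that defines the order. The result has been transferred to linear cellular automata, group shifts and metabelian groups.

Our method says nothing about unimodular equivalence in two, three or four variables. It spends two variables on the separated system, one on the degeneration of the orders, and two on passing from tuples of matrices to a pencil, and we do not know whether any of them can be saved. It does not treat equivalence to a Smith form either, since the fixed pencil $\la I-T$ is not diagonal. Finally, Corollary \ref{cor:ca} concerns algebraic conjugacy. It would be interesting to know whether it remains true for conjugacies that commute with the shifts but are not required to be additive.

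\end{document}
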